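\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{mathtools,amssymb,amsthm,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\bE}{\mathbf E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\sL}{\mathsf L}
\newcommand{\sm}{\mathsf m}
\newcommand{\f}{\mathfrak f}
\newcommand{\dd}{\mathrm d}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{Directed polymers and interfaces in a strongly correlated environment have a universal scaling limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

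\begin{abstract}
We consider an elastic manifold of internal dimension $D\le 3$ and arbitrary codimension, in a Gaussian environment which resembles a fractional Brownian field at large distances in the transversal directions. The case $D=1$ is a directed polymer, and the Brownian case in codimension one is the standard model for a domain wall of the random field Ising model. We show that the rescaled manifold and the fluctuations of its free energy converge. The limit is non-degenerate and non-Gaussian. It depends neither on the temperature nor on the short distance correlations of the environment. For polymers, this yields a self-similar directed landscape in every dimension. The proof does not use any exact formula. It relies on the log-concavity of the law of the environment seen from the manifold.
\end{abstract}

\maketitle

\section{Introduction}

The \textit{directed polymer in a random environment} was introduced in \cite{HH85} to describe an interface in a disordered planar magnet. Its phase diagram is now well understood. Junk and Lacoin proved in \cite{JL24} that the transition from weak to strong disorder is sharp, and the vicinity of the critical point is investigated in \cite{L25,JL26}. In weak disorder the polymer rescales to Brownian motion \cite{CY06}. What remains to be understood is the large scale behavior in strong disorder. There one expects that the temperature becomes irrelevant, and that the rescaled polymer converges to the optimal path of a universal, self-similar random landscape. In dimension $1+1$ and for short range disorder, this object is the directed landscape of \cite{DOV22}. In higher dimension, limits of this kind have been obtained for heavy tailed environments, where a few large weights dominate \cite{HM07}.

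\medskip

The same question arises for \textit{elastic manifolds} of internal dimension $D\ge 2$. The best known example is the domain wall of the random field Ising model, for which the environment is a Brownian motion in the transversal direction. The roughness exponent $(4-D)/3$ was predicted in \cite{GM82,V82}. The functional renormalization group \cite{F86} further predicts that large scales are governed by a zero temperature fixed point. For all fractional Brownian environments, the predicted exponents were established by Dembin, Elboim and Peled \cite{DEP25}. To our knowledge, the existence of a scaling limit has remained open.

\medskip

The present paper constructs this limit for $D\le 3$, in any codimension and for any Hurst index $H\in(0,1)$, and shows that it is universal within a class of Gaussian environments. The difficulty is that one cannot pass to the limit in the Hamiltonian. When the roughness exponent is smaller than one, which is always the case if $D\in\{2,3\}$, the fluctuations of the free energy are of smaller order than the volume. A change of the microscopic rules then modifies the energy of the optimal manifold by an amount which is much larger than the fluctuations to be identified. One has to show that this modification is deterministic to a high precision.

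\medskip

Our proof has two ingredients. The first is that the joint law of the manifold and of the environment \textit{seen from the manifold} is log-concave, although the Gibbs measure itself is not. The second is that the derivatives of the free energy with respect to the environment, the elastic kernel and the temperature are simple observables in these coordinates, whose variance is controlled by convexity. This gives a modulus of continuity for the centered free energy which is uniform in the lattice spacing (Proposition~\ref{key}). In particular, approximations with different spacings form a Cauchy sequence, and no compactness argument is needed to identify the limit.

\section{Model and results}

\subsection{Elastic manifolds in a correlated environment}
We fix $D\in\{1,2,3\}$, $d\ge 1$ and $H\in(0,1)$. Let $\rho(\dd k)=c|k|^{-d-2H}\dd k$ be the measure on $\R^d$, with $c$ chosen so that $\int|e^{ik\cdot y}-1|^2\rho(\dd k)=|y|^{2H}$. We consider a bounded measurable function $a\colon\R^d\to\R$ such that
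\begin{equation}\label{assump}
 \|a-1\|_\rho^2\coloneqq\int (a(k)-1)^2\rho(\dd k)<\infty .
\end{equation}
The environment $(\omega_v)_{v\in\Z^D}$ is an i.i.d.\ family of continuous centered Gaussian fields on $\R^d$, with $\omega_v(0)=0$ and
\begin{equation}\label{vario}
 \E\left[(\omega_v(y)-\omega_v(y'))^2\right]=\int |e^{ik\cdot(y-y')}-1|^2a(k)^2\rho(\dd k).
\end{equation}
The choice $a\equiv1$ gives the fractional Brownian field. Assumption \eqref{assump} allows, for instance, to mollify it with a compactly supported kernel, or to add to it an independent smooth short range Gaussian field of arbitrary strength.

Set $B_N\coloneqq\{1,\dots,N-1\}^D$. Given $\beta\in(0,\infty)$, let $\mathbf P^\beta_N$ be the law of the Gaussian field $h\colon\Z^D\to\R^d$ which vanishes outside $B_N$ and has density proportional to $\exp(-\frac\beta2\sum_{u\sim v}|h_u-h_v|^2)$, the sum being over edges. The Gibbs measure and the free energy are
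\begin{equation*}
 \mathbf P^\beta_{\omega,N}(\dd h)\coloneqq\frac{e^{\beta\sum_v\omega_v(h_v)}}{Z^\beta_N}\,\mathbf P^\beta_N(\dd h)
 \quad\text{ and }\quad F^\beta_N\coloneqq\frac1\beta\log Z^\beta_N,
\end{equation*}
where $Z^\beta_N$ is the normalizing constant. For $\beta=\infty$, we let $F^\infty_N$ be the maximum of $\sum_v\omega_v(h_v)-\frac12\sum_{u\sim v}|h_u-h_v|^2$, and the Gibbs measure is the Dirac mass at a measurably chosen maximizer. When $D=1$, this is a directed polymer in $\R^d$ with Gaussian steps.

\subsection{The predicted scaling}
A deformation of height $N^\zeta$ has an elastic cost of order $N^{D-2+2\zeta}$ and collects an energy of order $N^{D/2+H\zeta}$. These are balanced for
\begin{equation}\label{expo}
 \zeta\coloneqq\frac{4-D}{4-2H}\quad\text{ and }\quad \chi\coloneqq D-2+2\zeta=\frac D2+H\zeta .
\end{equation}
For polymers this is the prediction of \cite{MHKZ89}. It is proved in \cite{DEP25} that, for $a\equiv1$ and $\beta=\infty$, the height is of order $N^\zeta$ and the fluctuations of the free energy are of order $N^\chi$. That reference also identifies the tail exponents. When $D=d=1$ and $H=1/2$, the leading order of the ground state energy is obtained in \cite{OPW25}. The mean field limit $d\to\infty$ is studied in \cite{BK26}. None of these results is used below.

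\subsection{Main result}
We realize all system sizes on one probability space. Let $W$ be a complex white noise on $\R^D\times\R^d$, whose real and imaginary parts are independent with intensity $\dd x\,\rho(\dd k)$. For the system of size $N$ we take
\begin{equation}\label{coupling}
 \omega_v(y)=N^{\chi}\Re\int_{\square_v\times\R^d}a(N^{-\zeta}k)\big(e^{iN^{-\zeta}k\cdot y}-1\big)W(\dd x,\dd k),
 \qquad \square_v\coloneqq\frac{v+[0,1)^D}{N}.
\end{equation}
By \eqref{expo}, this environment has the law prescribed in \eqref{vario}. We sample $h$ from $\mathbf P^\beta_{\omega,N}$ and set $\phi_N(x)\coloneqq N^{-\zeta}h_{\lfloor Nx\rfloor}$ for $x\in[0,1)^D$. The symbol $\E$ includes this sampling.

\begin{theorem}\label{main}
Let $D\le3$, $d\ge1$ and $H\in(0,1)$. There exist a random continuous function $\varphi\colon[0,1]^D\to\R^d$ and a centered random variable $\cF$, both measurable with respect to $W$, such that the following hold for every $\beta\in(0,\infty]$ and every bounded $a$ satisfying \eqref{assump}.
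\begin{itemize}
 \item[(a)] The free energy fluctuations converge. For some $c,C>0$,
 \[ \E\Big[\big(N^{-\chi}(F^\beta_N-\E[F^\beta_N])-\cF\big)^2\Big]\le CN^{-c}. \]
 \item[(b)] The manifold converges, that is, $\lim_{N\to\infty}\E\big[\sup_x|\phi_N(x)-\varphi(x)|\big]=0$.
 \item[(c)] We have $\Var(\cF)>0$. For every non-zero $f\in L^2([0,1]^D,\R^d)$, the variable $\int f\cdot\varphi$ is neither constant nor Gaussian.
\end{itemize}
\end{theorem}

In particular, $\phi_N$ and the rescaled fluctuations converge in law, and the limit depends only on $(D,d,H)$. Since $\varphi$ is a function of the environment and does not depend on $\beta$, samples taken at two temperatures in the same environment have the same macroscopic shape. The construction extends to other domains, where it is covariant under rotations and dilations (Remark~\ref{covariance}).

\subsection{A directed landscape in every dimension}
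Let $D=1$, so that $\zeta=\frac{3}{4-2H}$ and $\chi=\frac{1+H}{2-H}$. We assume $H<1/2$, which is equivalent to $\chi<1$. Let $\bE^{m,x;n,y}$ denote the expectation for the bridge from $(m,x)$ to $(n,y)$ of a walk $X$ with centered Gaussian steps of covariance $\beta^{-1}\mathrm{id}$. The point-to-point free energy is
\begin{equation*}
 \sL(m,x;n,y)\coloneqq\frac1\beta\log\bE^{m,x;n,y}\Big[e^{\beta\sum_{j=m}^{n-1}\omega_j(X_j)}\Big]-\frac{|y-x|^2}{2(n-m)} .
\end{equation*}
For $\beta=\infty$ it is the maximum of $\sum_{j=m}^{n-1}(\omega_j(X_j)-\frac12|X_{j+1}-X_j|^2)$ over paths from $(m,x)$ to $(n,y)$.

\begin{theorem}\label{landscape}
Let $d\ge1$ and $H\in(0,1/2)$. There exists a non-degenerate random field $\cL$ such that the following holds for every $\beta$ and $a$ as in Theorem~\ref{main}. The limit $\f\coloneqq\lim_{n\to\infty} n^{-1}\E[\sL(0,0;n,0)]$ exists and is finite, and for all $s<t$, with $m=\lfloor Ns\rfloor$ and $n=\lfloor Nt\rfloor$,
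\begin{equation*}
 \lim_{N\to\infty}N^{-\chi}\Big(\sL(m,N^\zeta x;n,N^\zeta y)-(n-m)\f\Big)=\cL(s,x;t,y)
\end{equation*}
in probability, locally uniformly in $(x,y)$. Furthermore:
\begin{itemize}
 \item[(a)] For all $r<s<t$, almost surely, $\cL(r,x;t,z)=\max_{y\in\R^d}\{\cL(r,x;s,y)+\cL(s,y;t,z)\}$ for all $x,z$.
 \item[(b)] The field is stationary in time, and is independent over disjoint time intervals.
 \item[(c)] For every $\lambda>0$, the field $\lambda^{-\chi}\cL(\lambda s,\lambda^\zeta x;\lambda t,\lambda^\zeta y)$ has the same law as $\cL$.
\end{itemize}
\end{theorem}

One may regard $\cL$ as the fundamental solution of $\partial_tu=\frac12|\nabla u|^2+\xi-\infty$, where $\xi$ is white in time and fractional Brownian in space. This equation is scale invariant, so that it is not a perturbation of a linear equation at any scale.

\subsection{Scope of the result}
We use in an essential way that the elastic energy is quadratic, that heights are continuous, and that the environment is Gaussian. We also need $H>0$. Indeed, we show that microscopic details contribute at most on the scale $N^{D/2}$ to the fluctuations, and this is negligible only if $\chi>D/2$. We obtain no scaling limit for environments with decaying correlations, such as those of \cite{L11} or the i.i.d.\ environment of \cite{JL24}.

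\subsection{Organization of the paper}
Section~\ref{prelim} introduces a rescaled formulation and two tools. In Section~\ref{orga} we state the key comparison estimates and deduce item (a) of Theorem~\ref{main}. These estimates are proved in Section~\ref{proofkey}. Items (b) and (c) are proved in Section~\ref{shape}, and Theorem~\ref{landscape} in Section~\ref{prooflandscape}.

\section{Preliminaries}\label{prelim}

\subsection{Notation}
We write $\overline X\coloneqq X-\E[X]$ and $\|X\|_r\coloneqq\E[|X|^r]^{1/r}$. We fix a bounded Borel set $\Lambda\subset\R^D$ of positive measure, and let $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ denote the scalar product and the norm of $L^2(\Lambda)$. Operators act on $\R^d$-valued functions coordinate by coordinate. Their trace and Hilbert--Schmidt norm are computed on scalar functions.

A \textit{mesh} is a finite partition $V$ of $\Lambda$ into cells of positive measure, up to null sets. We let $|V|$ be the number of cells, $|v|$ the measure of a cell $v$, and $E_V$ the space of $\R^d$-valued functions which are constant on cells. For $b\colon\R^d\to\R$ bounded and $\phi\in E_V$, we set
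\begin{equation*}
 \eta^b(\phi)\coloneqq\Re\int_{\Lambda\times\R^d}b(k)\big(e^{ik\cdot\phi(x)}-1\big)W(\dd x,\dd k).
\end{equation*}
We take a version which is continuous on $E_V$. Since $H<1$, Kolmogorov's criterion shows that $\Xi(\eta^b)\coloneqq\sup_{\phi\in E_V}|\eta^b(\phi)|/(1+\|\phi\|)$ has moments of all orders.

We say that a non-negative self-adjoint operator $G$ \textit{lives on} $V$ if its range consists of functions constant on cells. Given such a $G$, $\psi\in E_V$ and $T>0$, we define
\begin{equation*}
 F(G,\psi,b,T)\coloneqq T\log\bE_{TG}\Big[e^{\eta^b(\psi+\phi)/T}\Big],
\end{equation*}
where under $\bE_{TG}$ the field $\phi$ is centered Gaussian with covariance $TG$. We also set
\begin{equation*}
 F(G,\psi,b,0)\coloneqq\max_{u\in E_V}\Big\{\eta^b(\psi+G^{1/2}u)-\tfrac12\|u\|^2\Big\}.
\end{equation*}
These quantities do not change if the mesh is refined. The associated Gibbs expectation of a function of $\phi$ is denoted by $\mu[\,\cdot\,]$.

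To recover our model, take $\Lambda=[0,1)^D$ and the cells $\square_v$. Let $Q_N$ be $N^2$ times the non-negative discrete Laplacian with Dirichlet condition on $B_N$. Let $G_N$ be its inverse, extended by zero on the orthogonal complement. By \eqref{expo} and \eqref{coupling},
\begin{equation}\label{rescaled}
 N^{-\chi}F^\beta_N=F(G_N,0,a_N,T_N),\quad\text{ where }\quad a_N\coloneqq a(N^{-\zeta}\cdot)\ \text{ and }\ T_N\coloneqq\beta^{-1}N^{-\chi},
\end{equation}
and $\phi_N$ is a sample of the corresponding Gibbs measure. Note that
\begin{equation}\label{small}
 \|a_N-1\|_\rho=N^{-H\zeta}\|a-1\|_\rho\quad\text{ and }\quad T_N|V|^{1/2}=\beta^{-1}N^{-H\zeta}.
\end{equation}

\subsection{The tilt symmetry}
The following is the statistical tilt symmetry of \cite{SVBO88}, which is also central in \cite{DEHP24,DEP25}. We abbreviate $F(\psi)=F(G,\psi,b,T)$, and for $f\in L^2(\Lambda,\R^d)$ we set
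\begin{equation}\label{defPhi}
 \Phi(f)\coloneqq\tfrac12\langle f,Gf\rangle+F(Gf)-F(0).
\end{equation}

\begin{lemma}\label{tilt}
The following hold, with $\mu$ the Gibbs measure for $\psi=0$.
\begin{itemize}
 \item[(a)] For $\psi_0\in E_V$, the process $(F(\psi_0+\psi)-\eta^b(\psi_0))_{\psi}$ has the same law as $(F(\psi))_\psi$. In particular $\E[F(\psi)]$ does not depend on $\psi$.
 \item[(b)] If $T>0$ then $\Phi(f)=T\log\mu[e^{\langle f,\phi\rangle/T}]$. If $T=0$ then $\Phi(f)\ge\langle f,\phi\rangle$ for any maximizer $\phi$.
 \item[(c)] If $T>0$ and $\phi,\phi'$ are two independent samples of $\mu$, then $\E[\|\phi'-\phi\|^2]=2dT\tr G$.
\end{itemize}
\end{lemma}

\begin{proof}
Item (a) holds because multiplying $W$ by $e^{ik\cdot\psi_0(x)}$ preserves its law. Item (b) is obtained by completing the square. For (c), note that $T\partial_s^2\Phi(sf)$ is the variance of $\langle f,\phi\rangle$ for the Gibbs measure in the environment shifted by $sGf$. Its law therefore does not depend on $s$. Since $\E[\Phi(sf)+\Phi(-sf)]=s^2\langle f,Gf\rangle$, Taylor's formula and Fubini's theorem give $\E[\Var_\mu\langle f,\phi\rangle]=T\langle f,Gf\rangle$. We conclude by summing over an orthonormal basis.
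\end{proof}

\subsection{Two variance bounds for log-concave measures}

\begin{lemma}\label{convex}
Let $U$ be a smooth convex function on $\R^m\times\R^n$, and let $(w,p)$ be a random vector with density proportional to $e^{-|w|^2/2-U(w,p)}$.
\begin{itemize}
 \item[(a)] For every polynomial $g$ on $\R^m$ we have $\Var(g(w))\le\E[|\nabla g(w)|^2]$. For $\ell\in\R^m$ and $r\ge1$ we have $\|\overline{\ell\cdot w}\|_r\le C\sqrt r\,|\ell|$, with $C$ universal.
 \item[(b)] We have $\Var(U(w,p))\le n+\E[|\nabla_wU(w,p)|^2]$.
\end{itemize}
\end{lemma}

Item (b) is a variant of the bound on the variance of the information content of \cite{N14,W14}. What matters for us is that it does not involve $m$.

\begin{proof}
By Pr\'ekopa's theorem \cite{P73}, the law of $w$ has a log-concave density with respect to the standard Gaussian measure. Such a law satisfies the Poincar\'e inequality with constant one. Its centered linear functionals have $L^r$ norms no larger than under the Gaussian measure \cite[Theorems 4.1 and 5.1]{BL76}. This is (a).

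For (b), let $A\coloneqq\Delta-\nabla(U+|w|^2/2)\cdot\nabla$ and $u\in C^\infty_c(\R^{m+n})$. Bochner's formula and the convexity of $U$ give
\begin{equation*}
 \E[(Au)^2]\ge\E\big[\|\nabla^2u\|_{\HS}^2+|\nabla_wu|^2\big].
\end{equation*}
Integrating by parts, first in all variables and then in $p$ only, we obtain
\begin{equation*}
 -\E[U\,Au]=\E[\nabla U\cdot\nabla u]=\E[\Delta_pu+\nabla_wU\cdot\nabla_wu]\le\big(n+\E[|\nabla_wU|^2]\big)^{1/2}\,\|Au\|_2,
\end{equation*}
where we used $(\Delta_pu)^2\le n\|\nabla^2u\|_{\HS}^2$. The variable $U$ is square integrable, as are $|w|^2$ and the logarithm of any log-concave density. Since $A(C_c^\infty)$ is dense among centered functions of $L^2$ (see \cite{CFM04}), the result follows.
\end{proof}

\section{Organization of the proof of Theorem~\ref{main}}\label{orga}

\subsection{The comparison estimates}
The next statement is the core of the paper. Its constants do not depend on the mesh.

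\begin{proposition}\label{key}
Let $G,G'$ live on a mesh $V$, and let $\psi,\psi'\in E_V$, $T\ge0$ and $r\ge1$. Let $b,b'$ be bounded by $B$. For a constant $C$ which depends only on $d,H,B$ and $|\Lambda|$, we have
\begin{align}
 \|\overline F(G,\psi,b,T)-\overline F(G,\psi',b,T)\|_r&\le C\sqrt r\Big(\int_\Lambda|\psi-\psi'|^{2H}\Big)^{1/2},\label{k1}\\
 \|\overline F(G,\psi,b,T)-\overline F(G,\psi,b',T)\|_2&\le C\|b-b'\|_\rho,\label{k2}\\
 \|\overline F(G,\psi,b,0)-\overline F(G',\psi,b,0)\|_2&\le C\|G-G'\|_{\HS}\int|k|^2b(k)^2\rho(\dd k),\label{k3}\\
 \|\overline F(G,\psi,b,T)-\overline F(G,\psi,b,0)\|_2&\le C\big(T|V|^{1/2}+(T\tr G)^{H/2}\big).\label{k4}
\end{align}
\end{proposition}

The centering is essential here, as the expectations typically diverge when the mesh is refined. The proposition allows us to define the free energy directly in the continuum.

\begin{proposition}\label{continuum}
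There exist centered $W$-measurable variables $\cF(G,\psi)$, indexed by non-negative Hilbert--Schmidt operators $G$ and by $\psi\in L^2(\Lambda,\R^d)$, with the following property. If $G'$ lives on $V$, $\psi'\in E_V$, $|b|\le B$ and $\tau\coloneqq T|V|^{1/2}$, then
\begin{multline*}
 \|\overline F(G',\psi',b,T)-\cF(G,\psi)\|_2\\
 \le C\Big(\|G-G'\|_{\HS}^{\frac H{2-H}}+\|\psi-\psi'\|^H+\|b-1\|_\rho+\tau+(\tau\|G'\|_{\HS})^{H/2}\Big).
\end{multline*}
\end{proposition}

\begin{proof}[Proof assuming Proposition~\ref{key}]
Consider first two pairs $(G,\psi)$ and $(G',\psi')$ defined on two meshes, and pass to the common refinement. For $b=\mathbf 1_{\{|k|\le K\}}$ we have $\|b-1\|_\rho\le CK^{-H}$ and $\int|k|^2b^2\dd\rho\le CK^{2-2H}$. Using \eqref{k2} twice and \eqref{k3} once, we get
\begin{equation*}
 \|\overline F(G,\psi,1,0)-\overline F(G',\psi,1,0)\|_2\le C\big(K^{-H}+K^{2-2H}\|G-G'\|_{\HS}\big).
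\end{equation*}
We take $K=\|G-G'\|_{\HS}^{-1/(2-H)}$. Together with \eqref{k1} and H\"older's inequality, this yields
\begin{equation*}
 \|\overline F(G,\psi,1,0)-\overline F(G',\psi',1,0)\|_2\le C\Big(\|G-G'\|_{\HS}^{\frac H{2-H}}+\|\psi-\psi'\|^H\Big).
\end{equation*}
Pairs defined on a mesh are dense, as one sees by projecting on finer and finer meshes. Hence $\overline F(\cdot,\cdot,1,0)$ has a unique continuous extension with values in $L^2$, which we call $\cF$. We conclude with \eqref{k2}, \eqref{k4} and $\tr G'\le|V|^{1/2}\|G'\|_{\HS}$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}(a)}
Let $G_\infty$ be the Dirichlet Green operator of the unit cube. For $j\in\{1,2,\dots\}^D$, it has the eigenfunction $e_j(x)=2^{D/2}\prod_i\sin(\pi j_ix_i)$ with eigenvalue $1/\lambda_j$, where $\lambda_j=\pi^2|j|^2$. It is Hilbert--Schmidt because $D\le3$. For $j\in B_N$, the functions $e^N_j(x)\coloneqq e_j(\lfloor Nx\rfloor/N)$ are orthonormal eigenfunctions of $Q_N$, with eigenvalues
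\[ \lambda^N_j=4N^2\sum_i\sin^2\Big(\frac{\pi j_i}{2N}\Big)\ge4|j|^2 . \]
For $j\notin B_N$ we set $e^N_j=0$ and $\lambda_j^N=\lambda_j$. Then
\begin{equation*}
 G_N-G_\infty=\sum_j\Big(\frac1{\lambda^N_j}-\frac1{\lambda_j}\Big)e^N_j\otimes e^N_j+\sum_j\frac{(e^N_j-e_j)\otimes e^N_j}{\lambda_j}+\sum_j\frac{e_j\otimes(e^N_j-e_j)}{\lambda_j}.
\end{equation*}
The terms within each sum are orthogonal. Moreover $|1/\lambda^N_j-1/\lambda_j|\le CN^{-2}$ and $\|e^N_j-e_j\|\le C\min(1,|j|/N)$. Thus
\begin{equation}\label{HSconv}
 \|G_N-G_\infty\|_{\HS}^2\le CN^{D-4}+C\sum_j|j|^{-4}\min(1,|j|^2/N^2)\le C/N .
\end{equation}
Item (a), with $\cF\coloneqq\cF(G_\infty,0)$, follows from \eqref{rescaled}, \eqref{small} and Proposition~\ref{continuum}. \qed

\begin{remark}\label{covariance}
The Dirichlet Green operator $G_\Omega$ of any bounded open set $\Omega\subset\R^D$ is Hilbert--Schmidt, so that $\cF(G_\Omega,\psi)$ is well defined. If $\sigma$ is a similarity of ratio $\lambda$, then
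\[ \big(\cF(G_{\sigma\Omega},\lambda^\zeta\psi\circ\sigma^{-1})\big)_\psi\quad\text{ has the same law as }\quad\big(\lambda^\chi\cF(G_\Omega,\psi)\big)_\psi . \]
Indeed, by \eqref{expo} this holds exactly for $\overline F(\cdot,\cdot,1,0)$, if one compares a discretization on $V$ with its image on $\sigma V$. Note that cells were not required to be cubes.
\end{remark}

\section{Proof of Proposition~\ref{key}}\label{proofkey}

\subsection{Reduction to finitely many modes}
Given $j\ge2$, we partition $\{1/j\le|k|\le j\}$ into finitely many sets $C_\ell$ of positive measure and of diameter at most $1/j$. Let $k_\ell$ be a point of minimal norm in the closure of $C_\ell$, and let $b_\ell$ be the $\rho$-average of $b$ on $C_\ell$. We approximate $\eta^b$ by
\begin{equation*}
 \eta^b_j(\phi)\coloneqq\Re\sum_{v,\ell}\sqrt{|v|\rho(C_\ell)}\;b_\ell\,z_{v\ell}\big(e^{ik_\ell\cdot\phi_v}-1\big),\qquad z_{v\ell}\coloneqq\frac{W(v\times C_\ell)}{\sqrt{|v|\rho(C_\ell)}} .
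\end{equation*}
The real and imaginary parts of the $z_{v\ell}$ are i.i.d.\ standard Gaussians. Uniformly in $j$, we have
\begin{equation}\label{uniform}
\begin{gathered}
 \sum_\ell\rho(C_\ell)b_\ell^2|e^{ik_\ell\cdot y}-1|^2\le C|y|^{2H},\qquad
 \sum_\ell\rho(C_\ell)(b_\ell-b'_\ell)^2\le\|b-b'\|_\rho^2,\\
 \kappa\coloneqq\sum_\ell\rho(C_\ell)b_\ell^2|k_\ell|^2\le\int|k|^2b^2\dd\rho .
\end{gathered}
\end{equation}
For each $\phi$, $\eta^b_j(\phi)$ converges to $\eta^b(\phi)$ in $L^2$. By the first bound in \eqref{uniform} and Kolmogorov's criterion, $\Xi(\eta^b_j-\eta^b)$ tends to zero in every $L^r$. For fixed $(G,\psi,T)$, the Gibbs mean of $\|\phi\|$ in an environment $\eta$ is at most $C'(1+\Xi(\eta))$. Hence the free energies in two environments $\eta,\eta'$ differ by at most $C'\,\Xi(\eta-\eta')(1+\Xi(\eta)+\Xi(\eta'))$.

It is thus sufficient to prove the proposition for $\eta_j^b$, with constants independent of $j$. For this field, $F$ is continuous in $(G,T)$ in every $L^r$. We may therefore assume that $G$ and $G'$ are invertible on $E_V$, and work at $T>0$ before letting $T$ tend to zero.

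Given an array of complex amplitudes $\alpha=(\alpha_{v\ell})$, we set
\begin{equation*}
 \cH(\phi)\coloneqq\Re\sum_{v,\ell}\alpha_{v\ell}z_{v\ell}e^{ik_\ell\cdot\phi_v}-\tfrac12\langle\phi,G^{-1}\phi\rangle
 \quad\text{ and }\quad K(\alpha,G,T)\coloneqq T\log\int_{E_V}e^{\cH(\phi)/T}\dd\phi .
\end{equation*}
With the choice
\begin{equation}\label{alpha}
 \alpha_{v\ell}=\sqrt{|v|\rho(C_\ell)}\;b_\ell\,e^{ik_\ell\cdot\psi_v},
\end{equation}
we have
\begin{equation}\label{FK}
 \overline F(G,\psi,b,T)=\overline K(\alpha,G,T)-\Re\sum_{v,\ell}\sqrt{|v|\rho(C_\ell)}\;b_\ell z_{v\ell}.
\end{equation}

\subsection{The environment seen from the manifold}
We sample $\phi$ from the Gibbs measure $\mu\propto e^{\cH/T}\dd\phi$ and set
\begin{equation*}
 w_{v\ell}\coloneqq z_{v\ell}e^{ik_\ell\cdot\phi_v}\quad\text{ and }\quad p\coloneqq G^{-1}\phi .
\end{equation*}
The array $w$ describes the environment seen from $\phi$, and $p$ is the elastic force. The following observation is elementary and we claim no priority for it.

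\begin{lemma}\label{logconcave}
For any $\alpha$, the pair $(w,p)$ has a density proportional to $e^{-|w|^2/2-U(w,p)}$, where
\begin{equation*}
 U(w,p)\coloneqq\log\int_{E_V}\exp\Big(\frac1T\Big[\Re\sum_{v,\ell}\alpha_{v\ell}w_{v\ell}(e^{ik_\ell\cdot u_v}-1)-\langle p,u\rangle-\tfrac12\langle u,G^{-1}u\rangle\Big]\Big)\dd u
\end{equation*}
is smooth and convex. Moreover $U(w,p)=(K-\cH(\phi))/T$.
\end{lemma}

\begin{proof}
The square bracket equals $\cH(\phi+u)-\cH(\phi)$. This gives the last identity, and shows that the Gibbs density at $\phi$ is $e^{-U(w,p)}$. For fixed $\phi$, the map $z\mapsto w$ is a rotation, and it preserves the Gaussian measure. The map $\phi\mapsto p$ is linear. This gives the formula for the density. Finally, the bracket is affine in $(w,p)$, so that $U$ is convex by H\"older's inequality.
\end{proof}

We use this lemma through the following scheme. Suppose that the parameters depend on $\theta$, and that $\partial_\theta K=\mu[Y_\theta]$ for an observable $Y_\theta$. By the inequalities of Minkowski and Jensen,
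\begin{equation}\label{scheme}
 \|\overline K_{\theta_1}-\overline K_{\theta_0}\|_r\le\int_{\theta_0}^{\theta_1}\|\overline{Y_\theta}\|_r\,\dd\theta,
\end{equation}
where the norm on the right is taken under the joint law of $(z,\phi)$ at the parameter $\theta$.

\subsection{Changing the environment}
We interpolate linearly between two arrays $\alpha$ and $\alpha'$. Then $Y_\theta=\Re\sum(\alpha'_{v\ell}-\alpha_{v\ell})w_{v\ell}$ is a linear function of $w$. By Lemma~\ref{convex}(a),
\begin{equation*}
 \|\overline K(\alpha,G,T)-\overline K(\alpha',G,T)\|_r\le C\sqrt r\Big(\sum_{v,\ell}|\alpha_{v\ell}-\alpha'_{v\ell}|^2\Big)^{1/2}.
\end{equation*}
In view of \eqref{uniform}, \eqref{alpha} and \eqref{FK}, this proves \eqref{k1} and \eqref{k2}. In the first case the last term of \eqref{FK} cancels. In the second case it contributes at most $|\Lambda|^{1/2}\|b-b'\|_\rho$.

\subsection{Changing the elastic kernel}
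Let $M\coloneqq G'-G$ and $G_\theta\coloneqq G+\theta M$, with $\alpha$ as in \eqref{alpha}. Then $Y_\theta=\frac12\langle p,Mp\rangle$. The law of $p$ is log-concave, but Lemma~\ref{logconcave} provides no uniform convexity in this variable. We recover it from the balance of forces, which expresses $p$ in terms of $w$ at low temperature.

Let $g=g(w)\in E_V$ be the force exerted by the environment, defined by
\begin{equation*}
 \langle g,u\rangle=\Re\sum_{v,\ell}i\,\alpha_{v\ell}w_{v\ell}\,k_\ell\cdot u_v\qquad\text{ for all }u\in E_V .
\end{equation*}
Thus $\nabla\cH(\phi)=g-p$. The map $w\mapsto g$ is linear, with norm at most $\sqrt\kappa$ by the Cauchy--Schwarz inequality. We have $\mu[\nabla\cH]=0$, and $\E[\phi]=0$ because the law of the environment is invariant under $y\mapsto-y$. Hence $\E[g]=0$. By Lemma~\ref{convex}(a), the covariance operator of $g$ is at most $\kappa\,\mathrm{id}$, and
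\begin{equation}\label{quadr}
 \Var\big(\tfrac12\langle g,Mg\rangle\big)\le\kappa\,\E[\|Mg\|^2]\le d\kappa^2\|M\|_{\HS}^2 .
\end{equation}

It remains to replace $g$ by $p$. Let $C'$ denote constants which may depend on $V,j,G,G'$, but not on $T$ or $\theta$. The Hessian of $\cH$ is bounded by $C'(1+|z|)$. An integration by parts gives
\begin{equation*}
 \mu\big[\|\nabla\cH\|^4\big]=-T\mu\big[\mathrm{div}(\|\nabla\cH\|^2\nabla\cH)\big]\le C'T(1+|z|)\,\mu\big[\|\nabla\cH\|^4\big]^{1/2}.
\end{equation*}
Therefore $\E[\|p-g\|^4]\le C'T^2$. Since $\|g\|\le\sqrt\kappa\,|z|$, it follows that $\langle p,Mp\rangle-\langle g,Mg\rangle$ tends to zero in $L^2$ as $T\to0$, uniformly in $\theta$. Combining \eqref{scheme} and \eqref{quadr} and letting $T\to0$, we obtain \eqref{k3}.

\subsection{Changing the temperature}
We have $\partial_TK=(K-\mu[\cH])/T=\mu[U]$, so the observable is now $U$ itself. Let $\phi'$ be a second sample of $\mu$. Differentiating the definition of $U$, and using Jensen's inequality and \eqref{uniform}, we obtain
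\begin{equation*}
 \E\big[|\nabla_wU|^2\big]\le\frac1{T^2}\,\E\Big[\sum_{v,\ell}|\alpha_{v\ell}|^2\big|e^{ik_\ell\cdot(\phi'_v-\phi_v)}-1\big|^2\Big]\le\frac C{T^2}\,\E\big[\|\phi'-\phi\|^2\big]^H .
\end{equation*}
Lemma~\ref{tilt}(c) applies to $\eta_j^b$ with the same proof, and the last expectation equals $2dT\tr G$. By Lemma~\ref{convex}(b),
\begin{equation*}
 \|\overline U\|_2\le\sqrt{d|V|}+CT^{H/2-1}(\tr G)^{H/2}.
\end{equation*}
The right-hand side is integrable at $T=0$, and \eqref{scheme} yields \eqref{k4}. \qed

\section{Proof of Theorem~\ref{main}(b) and (c)}\label{shape}

\subsection{Linear functionals of the manifold}
As in \cite{DEHP24,DEP25}, we read the position of the manifold from the response of the free energy to a force. Let $\Phi_N$ be defined by \eqref{defPhi} with the parameters in \eqref{rescaled}. By Lemma~\ref{tilt}(b) and Markov's inequality, for every $s>0$,
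\begin{equation}\label{sandwich}
 -\frac{\Phi_N(-sf)+T_N\mathsf e_-}s\le\langle f,\phi_N\rangle\le\frac{\Phi_N(sf)+T_N\mathsf e_+}s ,
\end{equation}
where $\mathsf e_\pm$ are non-negative and stochastically dominated by a standard exponential variable. As $\E[\Phi_N(\pm sf)]=\frac{s^2}2\langle f,G_Nf\rangle$, the two bounds are close in $L^1$, and
\begin{equation}\label{L1}
 \big\|\langle f,\phi_N\rangle-s^{-1}\Phi_N(sf)\big\|_1\le s\langle f,G_Nf\rangle+3T_N/s .
\end{equation}
Suppose that $f_N\to f$ in $L^2$. By Proposition~\ref{continuum}, \eqref{small} and \eqref{HSconv}, $\Phi_N(sf_N)$ converges in $L^2$ for each $s$. Its limit is $\frac{s^2}2\langle f,G_\infty f\rangle+\cF(G_\infty,sG_\infty f)-\cF(G_\infty,0)$. Hence \eqref{L1} shows that $\langle f_N,\phi_N\rangle$ is a Cauchy sequence in $L^1$, and that
\begin{equation}\label{derivative}
 \lim_{N\to\infty}\langle f_N,\phi_N\rangle=\lim_{s\downarrow0}\frac{\cF(G_\infty,sG_\infty f)-\cF(G_\infty,0)}s\qquad\text{ in }L^1 .
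\end{equation}
The right-hand side is $W$-measurable and does not depend on $\beta$ or $a$. From \eqref{sandwich} and \eqref{k1}, we also get for all $r\ge1$ and $s>0$
\begin{equation}\label{moments}
 \|\langle f,\phi_N\rangle\|_r\le C\Big(s\langle f,G_Nf\rangle+\sqrt r\,s^{H-1}\Big(\int|G_Nf|^{2H}\Big)^{1/2}+\frac{rT_N}s\Big).
\end{equation}

\subsection{Uniform convergence}
Let $P_t\coloneqq e^{-tQ_N}$, and let $p_t(x,y)$ be its kernel with respect to the Lebesgue measure. Comparing with the continuous time simple random walk on $\Z^D$, we have $p_t(x,y)\le Ct^{-D/2}e^{-|x-y|/\sqrt t}$ for $t\ge N^{-2}$.

Let $t=\ell^2\in[N^{-2},1]$. We apply \eqref{moments} to $f=tQ_Np_t(x,\cdot)$ times a coordinate vector of $\R^d$. Then $|G_Nf|=tp_t(x,\cdot)$, and
\begin{equation}\label{test}
 \langle f,G_Nf\rangle\le Ct\|p_{t/2}(x,\cdot)\|^2\le C\ell^{2-D}\quad\text{ and }\quad\int|G_Nf|^{2H}\le C\ell^{D+2H(2-D)} .
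\end{equation}
We choose $s=\ell^{\chi-\zeta}$. By \eqref{expo}, and since $T_N\le\beta^{-1}\ell^\chi$, each of the three terms in \eqref{moments} is at most of order $\ell^\zeta$. Thus
\begin{equation}\label{Besov}
 \|tQ_NP_t\phi_N(x)\|_r\le C_r\,t^{\zeta/2}.
\end{equation}
The bounds \eqref{test} also hold with $\ell=1/N$ for $f=N^{D-2}Q_N\mathbf 1_{\square_v}$, $v\in B_N$. Hence $\|N^{-2}Q_N\phi_N(x)\|_r\le C_rN^{-\zeta}$.

We now take $r=2D/\zeta$. The operator $P_{t/2}$ maps $L^r(\Lambda)$ to $L^\infty(\Lambda)$ with norm at most $Ct^{-D/(2r)}$. Using \eqref{Besov} at time $t/2$, and a union bound for the second estimate, we get for $t\in[2N^{-2},1]$
\begin{equation*}
 \E\Big[\sup_x|tQ_NP_t\phi_N(x)|\Big]\le Ct^{\zeta/4}\quad\text{ and }\quad\E\Big[\sup_x|N^{-2}Q_N\phi_N(x)|\Big]\le CN^{-\zeta/2}.
\end{equation*}
We write $\phi_N-P_t\phi_N=\int_0^tQ_NP_u\phi_N\,\dd u$. We use the second bound for $u\le2N^{-2}$, since $P_u$ is a contraction of $L^\infty$, and the first bound otherwise. This yields
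\begin{equation}\label{regular}
 \E\Big[\sup_x|\phi_N(x)-P_t\phi_N(x)|\Big]\le Ct^{\zeta/4}\qquad\text{ for }t\in[2N^{-2},1].
\end{equation}

For fixed $t$, we have $P_t\phi_N=\sum_{j\in B_N}e^{-t\lambda^N_j}e^N_j\int e^N_j\phi_N$. The integrals converge in $L^1$ by \eqref{derivative}. They are bounded in $L^1$ uniformly in $j$ and $N$, by \eqref{moments} with $s=1$. Moreover $\lambda^N_j\ge4|j|^2$, and $e^N_j\to e_j$ uniformly. Hence $P_t\phi_N$ converges, in expected supremum norm, to a random continuous function on $[0,1]^D$. Together with \eqref{regular}, this shows that $\phi_N$ converges in the same sense to a continuous limit $\varphi$. By \eqref{derivative}, $\varphi$ is $W$-measurable and does not depend on $\beta$ or $a$. This proves (b).

\subsection{Non-degeneracy}
Let $f\neq0$ and $\psi\coloneqq G_\infty f\ne0$. We set $X(s)\coloneqq\cF(G_\infty,s\psi)$, and let $Y(s)$ be the Wiener integral $\eta^1(s\psi)$, so that $\|Y(s)\|_2=cs^H$ with $c>0$. Passing to the limit in Lemma~\ref{tilt}(a), we see that $X$ has stationary increments, and that $X(s)-Y(s)$ has the same law as $X(0)=\cF$. By \eqref{derivative}, $(X(s)-X(0))/s$ converges to $\langle f,\varphi\rangle$ in $L^1$ as $s\downarrow0$.

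If $\cF=0$ almost surely, then $X(s)=Y(s)$, and $\|X(s)\|_1/s$ diverges as $s\downarrow0$. This is a contradiction, so $\Var(\cF)>0$.

The variable $\langle f,\varphi\rangle$ is centered. If it vanished almost surely, we would have
\[ \|X(s)-X(0)\|_1\le\lim_{n\to\infty}n\|X(s/n)-X(0)\|_1=0 . \]
This would imply $\|Y(s)\|_2\le2\|\cF\|_2$ for every $s$, which is again a contradiction.

Finally, we let $N\to\infty$ in \eqref{moments} with $s=r^{1/(4-2H)}$, and obtain $\|\langle f,\varphi\rangle\|_r\le Cr^{1/(4-2H)}$. This is $o(\sqrt r)$, so $\langle f,\varphi\rangle$ is not Gaussian. \qed

\section{Proof of Theorem~\ref{landscape}}\label{prooflandscape}

By Lemma~\ref{tilt}(a), there is a sequence $(\sm_n)$ such that $\E[\sL(m,x;n,y)]=\sm_{n-m}-\frac{|y-x|^2}{2(n-m)}$. We first prove convergence after subtracting $\sm_{n-m}$, and then identify the asymptotics of this sequence.

\subsection{The centered field}
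Let $\Lambda$ be an interval with integer endpoints containing the times considered. Let $s_N\to s$ and $t_N\to t$ be multiples of $1/N$, with $s<t$, and set
\begin{equation*}
 \cL^0_N(s,x;t,y)\coloneqq N^{-\chi}\big(\sL(Ns_N,N^\zeta x;Nt_N,N^\zeta y)-\sm_{N(t_N-s_N)}\big).
\end{equation*}
Let $G_{s,t}$ be the covariance operator of the Brownian bridge on $[s,t]$. Let $\psi_{s,x;t,y}$ be the affine function from $(s,x)$ to $(t,y)$, extended by zero. As in \eqref{rescaled},
\begin{equation*}
 \cL^0_N(s,x;t,y)=\overline F(G^N,\psi^N,a_N,T_N)-\frac{|y-x|^2}{2(t_N-s_N)},
\end{equation*}
where $G^N$ and $\psi^N$ are obtained by evaluating the kernel of $G_{s_N,t_N}$ and the function $\psi_{s_N,x;t_N,y}$ at the left endpoints of the cells. They converge in Hilbert--Schmidt norm and in $L^2$, respectively. By Proposition~\ref{continuum}, $\cL^0_N(s,x;t,y)$ converges in $L^2$ to
\begin{equation*}
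 \cL^0(s,x;t,y)\coloneqq\cF(G_{s,t},\psi_{s,x;t,y})-\frac{|y-x|^2}{2(t-s)} .
\end{equation*}
By \eqref{k1}, the map $(x,y)\mapsto\overline F(G^N,\psi^N,a_N,T_N)$ is $H$-H\"older in every $L^r$, uniformly in $N$. Kolmogorov's criterion then shows that the convergence is locally uniform in $(x,y)$, in probability, and that the limit is continuous in $(x,y)$. It also shows that this map differs from its value at $(0,0)$ by at most $\Xi_N(1+|x|+|y|)$, where $\Xi_N$ is bounded in every $L^r$.

\subsection{The mean}
For $\beta<\infty$ and $l<m<n$, the Markov property gives
\begin{equation}\label{CK}
 e^{\beta\sL(l,x;n,z)}=\Big(\frac{\beta(n-l)}{2\pi(m-l)(n-m)}\Big)^{d/2}\int_{\R^d}e^{\beta(\sL(l,x;m,y)+\sL(m,y;n,z))}\dd y .
\end{equation}
For $\beta=\infty$ the analogous identity holds with a maximum over $y$. When $l=0$, $m=N$, $n=2N$ and $x=z=0$, it implies that $N^{-\chi}(\sm_{2N}-2\sm_N)$ equals, up to $o(1)$, the expectation of
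\begin{equation*}
 T_N\log\int_{\R^d}\exp\Big(\frac{\cL^0_N(0,0;1,y)+\cL^0_N(1,y;2,0)}{T_N}\Big)\dd y,
\end{equation*}
or of the corresponding maximum if $T_N=0$. By the locally uniform convergence and the linear growth bound, Laplace's method shows that this variable converges in probability to the maximum of the limiting exponent. It is uniformly integrable, since it differs from the value of the exponent at $y=0$, which is bounded in $L^2$, by at most $C(1+\Xi_N^2)$. Hence
\begin{equation}\label{Delta}
 \lim_{N\to\infty}N^{-\chi}(\sm_{2N}-2\sm_N)=\Delta\coloneqq\E\Big[\max_y\{\cL^0(0,0;1,y)+\cL^0(1,y;2,0)\}\Big].
\end{equation}
The sequence $(\sm_n)$ is superadditive. For $\beta<\infty$ this follows from Jensen's inequality for the law of the bridge at an intermediate time, and for $\beta=\infty$ from pinning the path at the origin at that time. Thus $\f=\lim\sm_n/n$ exists. As $\chi<1$, \eqref{Delta} shows that $\f$ is finite and that
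\begin{equation*}
 N\f-\sm_N=\sum_{j\ge0}\frac{\sm_{2^{j+1}N}-2\sm_{2^jN}}{2^{j+1}}=N^\chi\Big(\frac\Delta{2-2^\chi}+o(1)\Big).
\end{equation*}
This proves the convergence in Theorem~\ref{landscape}, with
\begin{equation*}
 \cL(s,x;t,y)\coloneqq\cL^0(s,x;t,y)-\frac{\Delta\,(t-s)^\chi}{2-2^\chi}.
\end{equation*}
This field is non-degenerate by Theorem~\ref{main}(c).

Item (a) follows by applying Laplace's method in \eqref{CK}, first for $x,z$ in a countable dense set, and then for all $x,z$ by continuity and the growth bound. Item (b) is inherited from the discrete model. For (c), the law of $\sL$ does not depend on $N$, so it suffices to compare its limits along $N$ and along $\lfloor\lambda N\rfloor$. This is legitimate since the convergence holds for arbitrary sequences $s_N\to s$ and $t_N\to t$, locally uniformly in $(x,y)$. \qed

\end{document}
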